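# Global weak solutions for compressible Bingham fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions, for arbitrary data of finite energy, of the three dimensional equations of a compressible Bingham fluid with pressure $\rho^\gamma$, $\gamma>3/2$. The flow rule holds almost everywhere in the region occupied by the fluid, and almost everywhere in space-time if the yield stress vanishes at zero density. The proof rests on an $L^1$ estimate with a single logarithmic loss, of the kind developed by Klainerman and Rodnianski for singular transport equations, which rules out cavitation at small scales.

## 1. Introduction

We study the existence of global solutions, with large data, of the equations of a compressible viscoplastic fluid,
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\tag{1.1}$$
$$\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\mu\Delta u+(\lambda+\mu)\nabla\operatorname{div}u+\operatorname{div}\Sigma,\tag{1.2}$$
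$$\Sigma\in\tau(\rho)\,\partial\Phi(\nabla u).\tag{1.3}$$
They are posed in a bounded smooth domain $\Omega\subset\mathbb R^3$, with $u=0$ on $\partial\Omega$. We take $p(\rho)=\rho^\gamma$, $\mu>0$ and $3\lambda+2\mu\ge0$. The potential $\Phi\ge 0$ is a convex, $1$-Lipschitz function of a $3\times3$ matrix with $\Phi(0)=0$, and $\tau\ge0$ is the yield stress.

The Bingham fluid corresponds to $\Phi(\nabla u)=|D^0u|$, where $D^0u$ is the trace-free symmetric part of $\nabla u$. The flow rule (1.3) then prescribes $\Sigma=\tau D^0u/|D^0u|$ where the fluid is sheared, and $|\Sigma|\le\tau$ elsewhere. We shall write
$$\mathbb AB=\mu B+(\lambda+\mu)(\operatorname{tr}B)I,\qquad \mathbb T=\mathbb A\nabla u+\Sigma-pI,\qquad \nu=2\mu+\lambda .$$

For $\tau=0$, global weak solutions were obtained by Lions [L] and, in the range $\gamma>3/2$, by Feireisl, Novotný and Petzeltová [FNP]. For $\tau\neq0$ one has to exclude oscillations of both $\rho$ and $\nabla u$ in an approximating sequence, and each can drive the other. With bars denoting weak limits, one would like to use the inequality
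$$\overline{\mathbb T:\nabla u}\le\overline{\mathbb T}:\nabla u ,\tag{1.4}$$
which is normally derived by taking the velocity as a test function. This cannot be done here, since the available estimates place neither $p$ nor $\rho u\otimes u$ in $L^2$.

At constant density such difficulties are overcome by parabolic Lipschitz truncation [DRW]. Equation (1.2), however, is parabolic only where $\rho>0$. Positivity of the limiting density is not enough, because the approximate densities might vanish on a fine-grained set occupying a fixed fraction of the volume. This kind of cavitation has to be ruled out first.

The following heuristic shows how. Let $\chi$ be the indicator function of the cavities, so that $\frac d{dt}\|\chi\|_{L^1}=\int\chi\operatorname{div}u$. From (1.2),
$$\nu\operatorname{div}u=p-M\Sigma+\Delta^{-1}\operatorname{div}\big(\rho(\partial_t+u\cdot\nabla)u\big),\qquad M\Sigma=\partial_i\partial_j\Delta^{-1}\Sigma_{ij}.$$
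After an integration by parts in time, the last term does not see the fine structure of $\chi$. Dropping it, and noting that $p\chi=0$, we are left with
$$\frac d{dt}\|\chi\|_{L^1}=\int a:M^*\chi,\qquad a=-\Sigma/\nu .$$
This is the $L^1$ balance of a singular transport equation $\partial_t\chi=a:M^*\chi$ with a bounded coefficient.

Such equations were studied by Klainerman and Rodnianski [KR]. Their idea is to work in $L^1$ although Calderón–Zygmund operators are unbounded there, and to arrange the estimates so that this failure costs exactly one logarithm. Their multilinear estimates require Besov regularity of $a$, which we do not have. The principle still applies, because $\chi$ stays bounded, and we use their level set estimate for $M$ in its dual form. It gives $y'\le Cy\log(1/y)$ for the volume $y$ of the cavities. Hence $y$ remains zero. With any higher power of the logarithm this conclusion would be lost.

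Once cavitation is excluded, we prove (1.4) by comparing the velocity with the solution of a linear problem for which an energy inequality is available. The difference solves a heat equation weighted by the rough density. We show that its gradient is compact by estimating each parabolic Littlewood–Paley coefficient separately, using a Liouville theorem.

To state the result, assume that $\tau$ is bounded and
$$|\tau(a)-\tau(b)|\le C|a^{\gamma/2}-b^{\gamma/2}|,\qquad a,b\ge0 .\tag{1.5}$$
Let $\mathcal C$ be the closed convex hull of the range of $\partial\Phi$. Define the energy
$$\mathcal E(\rho,m)=\int_\Omega\Big(\frac{|m|^2}{2\rho}+H(\rho)\Big)dx,\qquad H(\rho)=\frac{\rho^\gamma}{\gamma-1},$$
where on $\{\rho=0\}$ the quotient is $0$ if $m=0$ and $+\infty$ otherwise.

**Theorem 1.1 (Main Theorem).** *Let $\gamma>3/2$, $\rho_0\ge0$, $\rho_0\not\equiv0$ and $\mathcal E(\rho_0,m_0)<\infty$. There exist $\rho\ge0$, $u$, $\Sigma$ on $(0,\infty)\times\Omega$ with the following properties.*

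1. *For every $T$,*
$$\rho\in C_w([0,T];L^\gamma),\qquad \rho u\in C_w([0,T];L^{\frac{2\gamma}{\gamma+1}}),\qquad u\in L^2(0,T;H^1_0).\tag{1.6}$$
*The pair $(\rho,\rho u)$ has initial value $(\rho_0,m_0)$. Equation (1.1) holds in the renormalized sense (2.2), and (1.2) holds in distributions.*

2. *The yield condition $\Sigma\in\tau(\rho)\mathcal C$ holds a.e., and for every $t$,*
$$\mathcal E(\rho,\rho u)(t)+\int_0^t\!\!\int_\Omega\big(\mathbb A\nabla u:\nabla u+\tau(\rho)\Phi(\nabla u)\big)\le\mathcal E(\rho_0,m_0).$$

3. *The flow rule (1.3) holds a.e. on $\{\rho>0\}$. If $\tau(0)=0$, it holds a.e. in $(0,\infty)\times\Omega$.*

**Remark 1.2.** An example with $\tau(0)=0$ is the capped Coulomb law $\tau=\min(\kappa p,\tau_0)$. A constant yield stress is also allowed. In that case we do not prove the flow rule inside the vacuum $\{\rho=0\}$, where our information is limited to item 2.

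**Remark 1.3.** The range of $\gamma$ is that of [FNP] and includes the monatomic value $5/3$. For Newtonian fluids on the torus, the recent preprint [HPZ] reaches $\gamma>4/3$. We have not attempted such an extension.

The incompressible Bingham fluid is treated in [DuL]. In the compressible case, Basov and Shelukhin [BS] solved the problem in one dimension. In several dimensions, Mamontov [M] assumed viscous potentials of exponential type, and Feireisl, Liao and Málek [FLM] used a constitutive law which forces $\operatorname{div}u$ to be bounded. Steady non-Newtonian flows are constructed in [BSz]. The dissipative solutions of [AFN], [BLS] satisfy only relaxed formulations of the equations.

The closest result is due to Pokorný and Szlenk [PS]. They consider bounded nonlinear perturbations of the Newtonian stress and also rely on a logarithmic inequality. They work with the Stokes approximation, which has no inertia, so that the velocity is an admissible test function. We know of no earlier existence theorem for (1.1)–(1.3) with large data in more than one dimension, for any $\gamma$.

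Our final step uses the pressure defect and its $1/\gamma$-th power, both introduced by Bresch and Burtea [BB]. The blow-up argument in Section 2 follows the compactness method of [AL], [Si], and Lemma 2.4 is a variant of an estimate of Dorronsoro [Do]. Proposition 2.3 makes no reference to the constitutive law and may be useful for other systems with a rough density.

## 2. Preliminary results

We start with the facts that we take from the Newtonian theory. Put $\Omega_T=(0,T)\times\Omega$ and $\gamma'=\gamma/(\gamma-1)$. Note that $\gamma>3/2$ means $2\gamma'<6$.

For $u\in L^2H^1$ and a vector valued $g\in L^2_{loc}$, write $\dot g=\partial_tg+\operatorname{div}(gu)-g\operatorname{div}u$. By the commutator lemma of DiPerna and Lions [DL], if $\dot g\in L^1_{loc}$ and $B$ is $C^1$ with bounded gradient, then
$$\big(B(g)\big)^{\cdot}=\nabla B(g)\cdot\dot g .\tag{2.1}$$

We always extend $(\rho,u)$ by zero outside $\Omega$, and by $(\rho_0,0)$ for $t<0$. The pair is called renormalized if
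$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)=\big(b(\rho)-\rho b'(\rho)\big)\operatorname{div}u\quad\text{in }\mathcal D'\big((-\infty,T)\times\mathbb R^3\big)\tag{2.2}$$
for every $b\in C^1[0,\infty)$ which is affine near infinity. We fix smooth concave functions $T_k$ with $T_k(r)=r$ for $r\le k$ and $T_k(r)=2k$ for $r\ge3k$.

**Theorem 2.1** ([FNP], [F, Chapter 6], [NS, Chapter 7]). *Let $\gamma>3/2$.*

*(i) For data as in Theorem 1.1 and a given $g\in L^\infty(\Omega_T)$, the system (1.1), (1.2), with $g$ in place of $\operatorname{div}\Sigma$, has a renormalized weak solution in the class (1.6). It satisfies $\rho\in C([0,T];L^1)$ and*
$$\mathcal E(\rho,\rho u)(t)+\int_0^t\!\!\int\mathbb A\nabla u:\nabla u\le\mathcal E(\rho_0,m_0)+\int_0^t\!\!\int g\cdot u .$$

*(ii) Let $(\rho_n,u_n)$ be renormalized, with $\rho_n\to\rho$ in $C_wL^\gamma$ and $u_n\rightharpoonup u$ in $L^2H_0^1$. If, for some $r>2$,*
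$$\sup_k\limsup_n\|T_k(\rho_n)-T_k(\rho)\|_{L^r(\Omega_T)}<\infty,$$
*then $(\rho,u)$ is renormalized.*

The energy inequality is usually stated for a.e. $t$. It extends to every $t$ by the weak lower semicontinuity of $\mathcal E$.

The logarithmic estimate will be used in the following form.

**Lemma 2.2.** *Let $\Sigma$ vanish outside $\Omega$, with $|\Sigma|\le K$. There are $c,C>0$, depending only on $K$ and $\Omega$, such that*
$$\big\|(|M\Sigma|-L)_+\big\|_{L^3}\le Ce^{-cL},\qquad L\ge0 .$$

**Proof.** The Calderón–Zygmund inequality gives $\|M\Sigma\|_{L^s}\le C_0s$ for $s\ge3$. Hence
$$\int(|M\Sigma|-L)_+^3\le L^{3-s}(C_0s)^s.$$
For $L\ge3eC_0$ take $s=L/(eC_0)$. For smaller $L$ take $s=3$. ∎

The rest of this section is devoted to the following compactness statement.

**Proposition 2.3.** *Let $E\subset\Omega_T$ be compact, $\gamma>3/2$ and $1<q<2$. Suppose that $\rho_n\ge0$, $\rho_nw_n\in L^1$, and that in $\mathcal D'(\Omega_T)$*
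$$\partial_t\rho_n+\operatorname{div}m_n=0,\qquad \partial_t(\rho_nw_n)+\operatorname{div}(m_nw_n)-\Delta w_n=\operatorname{div}G_n+g_n .$$
*Assume that $w_n\rightharpoonup w$ in $L^2H^1_0$, that $G_n$ converges strongly in $L^q(\Omega_T)$, and that*
$$A_n=\rho_n^\gamma+|m_n|^q+|m_nw_n|^q+|w_n|^2+|\nabla w_n|^2+|G_n|+|g_n|$$
*is bounded in $L^1(\Omega_T)$. Assume finally that*
$$\lim_{\kappa\to0}\limsup_n\big|E\cap\{\rho_n<\kappa\}\big|=0 .\tag{2.3}$$
*Then $\nabla w_n\to\nabla w$ in $L^1(E)$.*

In the proof all functions are extended by zero outside $\Omega_T$. Let $Q_R=(-R^2,R^2)\times B_R$ and $Q_R(z)=z+Q_R$, and let $(h)_Q$ denote the average of $h$ over $Q$. For $z=(t,x)$ and $k\in\mathbb Z$, put
$$h^{z,k}(s,y)=h(t+4^{-k}s,\;x+2^{-k}y),\qquad \mathcal S^\psi_Kh(z)=\Big(\sum_{k\ge K}\Big|\int h^{z,k}\otimes\psi\Big|^2\Big)^{1/2}.$$
Suppose that $\int\psi=0$ and $|\psi|+|\nabla_{s,y}\psi|\le A(1+|(s,y)|)^{-10}$. The Littlewood–Paley inequality for parabolic dilations [St, Chapter I] states that, uniformly in $K$,
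$$\|\mathcal S_K^\psi h\|_{L^r}\le C_rA\|h\|_{L^r},\qquad1<r<\infty .\tag{2.4}$$

Fix $\epsilon\in(0,1/2)$ such that $H^{1-\epsilon}(B_1)$ embeds compactly in $L^{2\gamma'}(B_1)$. We use three seminorms:
$$[F]=\sup\Big\{\Big|\int F\zeta\Big|:\ \zeta\in C_c^\infty(Q_1),\ \int\zeta=0,\ \|\zeta\|_{H^\epsilon(\mathbb R^4)}\le1\Big\},$$
$$\mathcal N(F)=\sum_{j\ge0}2^{-j/2}\big[F(4^j\cdot,2^j\cdot)\big],$$
$$\{G\}_J=\sup\Big\{\Big|\int G\cdot\nabla\zeta\Big|:\ \zeta\in C_c^\infty(Q_J),\ \|\zeta\|_{C^8}\le1\Big\}.$$

**Lemma 2.4.** *With norms taken in the variable $z$,*
$$\Big\|\Big(\sum_k\mathcal N(F^{z,k})^2\Big)^{1/2}\Big\|_{L^2}\le C\|F\|_{L^2},\qquad \Big\|\Big(\sum_k\{G^{z,k}\}_J^2\Big)^{1/2}\Big\|_{L^q}\le C_J\|G\|_{L^q}.$$

**Proof.** The $j$-th term of $\mathcal N(F^{z,k})$ is $2^{-j/2}[F^{z,k-j}]$, so for the first bound we may replace $\mathcal N$ by $[\,\cdot\,]$. Let $\phi\in C_c^\infty(Q_1)$ have integral one, and let $\chi\in C_c^\infty$ equal one on $Q_1$. By the Poincaré inequality,
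$$[F]\le C\|\nabla_{s,y}\phi*F\|_{L^2(Q_1)}+\|\chi(F-\phi*F)\|_{H^{-\epsilon}}.$$
We square, integrate over all translates of $F$, and apply Plancherel's theorem. After rescaling this gives
$$\int[F^{z,k}]^2dz\le C\int\min\big(|\xi^{(k)}|^2,|\xi^{(k)}|^{-2\epsilon}\big)|\hat F(\xi)|^2d\xi,\qquad \xi^{(k)}=(4^{-k}\xi_0,2^{-k}\xi').$$
The sum of these multipliers over $k$ is bounded.

For the second bound let $\chi_J\in C_c^\infty(Q_{2J})$ equal one on $Q_J$. Expanding in a Fourier series on a box containing $Q_{2J}$, we write an admissible $\zeta$ as
$$\zeta=\sum_{l\in\mathbb Z^4}c_l\,\chi_Je_l,\qquad |c_l|\le C_J(1+|l|)^{-8}.$$
Each $\nabla(\chi_Je_l)$ satisfies the hypothesis of (2.4) with $A=C_J(1+|l|)^2$, and we can sum over $l$. ∎

Keep $\phi$ as above. Fix an even $\varphi\in C_c^\infty(-1,1)$ of integral one, and write $\tilde h=\varphi*_sh$ for mollification in time. From now on $\psi=\nabla_{s,y}\tilde\phi$ and $F_n=\nabla w_n$.

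Let $\theta\in(0,1/4)$ be a constant, depending only on $\gamma$, to be chosen below. Call $z\in E$ *$(n,L)$-good* if
$$(A_n)_{Q_R(z)}\le L,\qquad\big((1-L\rho_n)_+\big)_{Q_R(z)}\le\theta\qquad\text{for all }R\le1/L .\tag{2.5}$$
The second condition implies $(\rho_n)_{Q_R(z)}\ge1/(2L)$. Put $\beta=\min\big(\frac17,\frac{q-1}{2q}\big)$.

**Lemma 2.5.** *For every $L\ge1$ and $\delta>0$ there is $J$ such that, for all $n$, all $(n,L)$-good $z$ and all $k\ge J$,*
$$\Big|\int F_n^{z,k}\otimes\psi\Big|\le\delta\,\mathcal N(F_n^{z,k})+J\{G_n^{z,k}\}_J+2^{-k\beta/2}.\tag{2.6}$$

The proof is given at the end of the section.

**Proof of Proposition 2.3.** We have $(1-L\rho_n)_+\le 1_{E\cap\{\rho_n<1/L\}}+1_{E^c}$. The weak type bound for the parabolic maximal function, assumption (2.3) and the Lebesgue density theorem therefore give
$$\lim_{L\to\infty}\limsup_n\big|\{z\in E:\ z\text{ is not }(n,L)\text{-good}\}\big|=0 .$$
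On this exceptional set we estimate $\mathcal S_K^\psi F_n$ in $L^1$ by Cauchy–Schwarz and (2.4).

On the good set we use (2.6) and Lemma 2.4. If $G$ is the limit of $G_n$ and $K\ge J$, the $L^1$ norm of $\mathcal S_K^\psi F_n$ over the good set is at most
$$C\delta+C_J\|G_n-G\|_{L^q}+CJ\Big\|\Big(\sum_{k\ge K}\{G^{z,k}\}_J^2\Big)^{1/2}\Big\|_{L^q}+C2^{-K\beta/2}.$$
Let successively $n\to\infty$, $K\to\infty$, $\delta\to0$ and $L\to\infty$. With $F=\nabla w$ we also have $\mathcal S^\psi_KF\to0$ in $L^2$. Interpolating with the $L^2$ bound, we obtain
$$\lim_{K\to\infty}\limsup_n\|\mathcal S^\psi_K(F_n-F)\|_{L^{4/3}(E)}=0.\tag{2.7}$$

The Fourier transform of $\psi$ does not vanish in a punctured neighborhood of the origin. Hence there is a Schwartz function $\psi^*$, with Fourier support in an annulus, such that for $h,h'\in L^2$
$$\int hh'=\sum_k\int\Big(\int h^{z,k}\psi^*\Big)\cdot\Big(\int h'^{\,z,k}\psi\Big)dz .$$
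Apply this to the components of $F_n-F$ and of a field $h_n$, supported in $E$, with $|h_n|\le1$ and $h_n\cdot(F_n-F)=1_E|F_n-F|$.

For fixed $K$ the sum over $k<K$ tends to zero, since $\hat F_n-\hat F\to0$ locally uniformly. The remaining sum is bounded by $\int\mathcal S_K^{\psi^*}h_n\,\mathcal S_K^\psi(F_n-F)$. Let $O\supset E$ be open. By (2.4) with $r=4$ and $r=2$, the integral over $O$ is at most
$$C\|\mathcal S^\psi_K(F_n-F)\|_{L^{4/3}(E)}+C|O\setminus E|^{1/4}.$$
The integral over the complement of $O$ is at most $C_O2^{-K}$, by the decay of $\psi^*$. The proposition follows from (2.7) on shrinking $O$ to $E$. ∎

For Lemma 2.5 we need a Liouville theorem.

**Lemma 2.6.** *For every $N>0$ there is $\theta\in(0,1/4)$ with the following property. Let $0\le\varrho\in L^\gamma_{loc}(\mathbb R^3)$, $v\in C^\infty(\mathbb R;L^{2\gamma'}_{loc})$ and $F\in\mathcal D'(\mathbb R^4)$ satisfy*
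$$\varrho v=\operatorname{div}F,\qquad\nabla v=\partial_sF,\qquad\operatorname{curl}F=0.\tag{2.8}$$
*Suppose that for some $L\ge1$, all $\Lambda=2^j\ge1$, all $i\ge0$ and all $\zeta\in C_c^\infty(Q_1)$ of mean zero,*
$$\big((1-L\varrho)_+\big)_{B_\Lambda}\le\theta,\qquad\int_{Q_\Lambda}(1+\varrho)|\partial_s^iv|^2\le C_i\Lambda^N,\tag{2.9}$$
$$\Big|\int F(\Lambda^2s,\Lambda y)\,\zeta\Big|\le C_\zeta\Lambda^{1/2}.\tag{2.10}$$
*Then $F$ is constant.*

**Proof.** Each $h=\partial_s^iv$ solves $\varrho\partial_sh=\Delta h$. The left side takes values in $L_{loc}^{2\gamma/(\gamma+1)}\subset H^{-1}_{loc}$, so $h\in C^\infty(\mathbb R;H^1_{loc})$. Put
$$e(h,\Lambda)=\int_{Q_\Lambda}(1+\varrho)h^2.$$
Testing with $\chi^2h$ and $\chi^2\partial_sh$, for a cutoff $\chi$ adapted to $Q_\Lambda\subset Q_{2\Lambda}$, gives
$$\int_{Q_\Lambda}|\nabla h|^2\le C\Lambda^{-2}e(h,2\Lambda),$$
$$\int_{Q_\Lambda}\varrho|\partial_sh|^2\le C\int_{Q_{2\Lambda}}\big(\Lambda^{-2}|\nabla h|^2+\Lambda^{-1}|\nabla h||\partial_sh|\big),$$
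with absolute constants.

The set $B_\Lambda\cap\{\varrho<1/(2L)\}$ has measure at most $2\theta|B_\Lambda|$. On it we use the inequalities of Hölder and Sobolev, followed by the first estimate above for $\partial_sh$. This yields
$$e(\partial_sh,\Lambda)\le(1+2L)\int_{Q_\Lambda}\varrho|\partial_sh|^2+C\theta^{2/3}e(\partial_sh,2\Lambda),$$
again with an absolute $C$. Choose $\theta$ so that $C\theta^{2/3}\le2^{-N-2}$. The three estimates and Young's inequality give
$$e(\partial_sh,\Lambda)\le2^{-N-1}e(\partial_sh,2\Lambda)+C_{L,N}\Lambda^{-4}e(h,4\Lambda).$$
By (2.9) this can be iterated in $\Lambda$. It shows that if $e(h,\Lambda)=O(\Lambda^{N'})$ with $N'\le N$, then $e(\partial_sh,\Lambda)=O(\Lambda^{N'-4})$. Thus $\partial_s^iv=0$ as soon as $4i>N$.

We can now write $v=\sum_{i\le I}s^iv_i(y)$ and $F=\sum_{i\le I+1}s^iF_i(y)$. Take $\zeta=\zeta_1(s)\zeta_2(y)$ in (2.10), with $\int s^j\zeta_1=\delta_{ij}$ for $0\le j\le I+1$. Then
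$$\Big|\int F_i(\Lambda y)\zeta_2(y)\,dy\Big|\le C\Lambda^{1/2-2i}\tag{2.11}$$
for every $\zeta_2\in C_c^\infty(B_1)$, where $\zeta_2$ must have mean zero if $i=0$.

The field $F_{I+1}$ is divergence and curl free, hence harmonic. By (2.11) and the mean value property it vanishes, so $v_I$ is a constant. Fix $\omega\in C_c^\infty(B_1)$ with $\omega\ge0$ and $\omega=1$ on $B_{1/2}$. Testing $\varrho v_I=\operatorname{div}F_I$ with $\omega(y/\Lambda)$ gives $|v_I|\Lambda^3\le C\Lambda^{5/2}$. Thus $v_I=0$, and by induction $v=0$.

Finally $F=F_0$ is harmonic, and (2.11) shows that it is constant. ∎

**Proof of Lemma 2.5.** Suppose that for some $L$ and $\delta$ no such $J$ exists. For each $J$ choose $n$, $z$ and $k\ge J$ violating (2.6). Let $a$ be the left side of (2.6) and $R=2^{-k}$. Write $\rho,m,w,F,G,g$ for the rescaled functions $\rho_n^{z,k},\dots,g_n^{z,k}$. Then
$$\mathcal N(F)\le a/\delta,\qquad\{G\}_J\le a/J,\qquad R^{\beta/2}\le a,\tag{2.12}$$
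and
$$\nabla w=RF,\qquad\partial_s\rho=-R\operatorname{div}m,\qquad\partial_s(\rho w)=R\operatorname{div}(F+G-mw)+R^2g .\tag{2.13}$$

*Step 1: freezing the density.* We work on an arbitrary fixed cylinder, with $J$ large. In this step constants may depend on the cylinder and on $L$.

By (2.5) and (2.13), the integral of $\rho(s)$ against a fixed test function varies by $O(R)$. Thus $\rho$ is locally bounded in $L^\infty_sL^1_y$. Since $\|\rho\|_{4/3}^2\le\|\rho\|_1^{1/2}\|\rho\|_{3/2}^{3/2}$, it is also locally bounded in $L^2_sL^{4/3}_y$.

With $\omega$ as in the preceding proof, put
$$I_0(s)=\int\rho\,\omega\,dy,\qquad I_1(s)=\int\rho w\,\omega\,dy,\qquad\bar w(s)=(w(s))_{B_1}.$$
Both $I_0$ and $I_1$ vary by $O(R)$, and $I_0$ is bounded above and below. The Poincaré inequality gives $w-\bar w=O(R)$ in $L^2H^1$, hence $I_1-I_0\bar w=O(R)$ in $L^1_s$. As $\bar w$ is bounded in $L^2_s$, there is a bounded constant $w_*$ with $\bar w-w_*=O(R)$ in $L^1_s$. Therefore
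$$W=\frac{w-w_*}R$$
is the sum of a function bounded in $L^2H^1$ and a function of $s$ alone bounded in $L^1_s$. It satisfies $\nabla W=F$ and
$$\partial_s(\rho W)=\operatorname{div}\big(F+G-m(w-w_*)\big)+Rg .$$
The set where $|w-w_*|>R^{1/2}$ has measure $O(R^{1/2})$, and $m(w-w_*)$ is bounded in $L^q$. Hence $m(w-w_*)=O(R^\beta)$ in $L^1$.

Let $\rho^0(y)=\frac12\int_{-1}^1\rho\,ds$. By (2.13), $|\int(\rho(s)-\rho^0)h\,dy|\le CR\|\nabla h\|_{L^\infty}$ for $h$ supported in a fixed ball. If instead $h\in L^2H^1$ has compact support, we mollify it in $y$ at scale $r$. The error is $O(r^{1/4})$ in $L^2L^4$, and we obtain
$$\Big|\iint(\rho-\rho^0)h\Big|\le C\big(r^{1/4}+Rr^{-3/2}\big)\|h\|_{L^2H^1}.$$
Take $r=R^{4/7}$ and apply these two bounds to the two parts of $W$. We conclude that
$$\rho^0\partial_sW=\operatorname{div}(F+G)+O(R^\beta),\tag{2.14}$$
uniformly on bounded sets of test functions.

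*Step 2: passage to the limit.* Put
$$F_J=a^{-1}\Big(\tilde F-\int F\phi\Big),\qquad v_J=a^{-1}\partial_s\tilde W .$$
Then $\nabla v_J=\partial_sF_J$, $\operatorname{curl}F_J=0$, and
$$\Big|\int F_J\otimes\nabla_{s,y}\phi\Big|=1 .\tag{2.15}$$
By (2.12) and (2.14), $\rho^0v_J-\operatorname{div}F_J$ and all its $s$-derivatives tend to zero in $\mathcal D'(\mathbb R^3)$, locally uniformly in $s$.

The next bounds are rescaled forms of estimates on the unit cylinder. The exponent $N$ in them may increase from line to line, but depends only on $\gamma$. Apply the bound $\mathcal N(F)\le a/\delta$ to test functions of the form $\zeta-(\int\zeta)\phi$. It gives
$$\|\partial_s^iF_J(s)\|_{H^{-\epsilon}(B_{2\Lambda})}\le C_i\Lambda^N,\qquad|s|\le\Lambda^2 .$$
Consequently $\partial_s^iv_J(s)$ is bounded in $H^{1-\epsilon}(B_\Lambda)$ by $C_i\Lambda^N$, up to an additive constant. This constant obeys a bound of the same form for large $J$. Indeed, $\int\rho^0\omega$ is bounded below, $\rho^0$ is bounded in $L^\gamma(B_1)$, and
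$$\int\rho^0\,\partial_s^iv_J\,\omega\,dy=-\int\partial_s^iF_J\cdot\nabla\omega\,dy+o(1).$$

Along a subsequence, $v_J\to v$ in $C^\infty(\mathbb R;L^{2\gamma'}_{loc})$, $F_J\to F_\infty$ in distributions, and $\rho^0\rightharpoonup\varrho$ in $L^\gamma_{loc}$. These limits satisfy (2.8).

The functions $\rho$ have the same weak limit $\varrho$. By (2.5) and convexity, $(\varrho^\gamma)_{B_\Lambda}\le L$ and the first inequality of (2.9) holds. The second follows from the bounds on $v_J$, with an exponent $N$ depending only on $\gamma$. We take for $\theta$ the value which Lemma 2.6 assigns to this $N$.

Finally, (2.10) follows from $\mathcal N(F)\le a/\delta$ by moving the time mollifier onto $\zeta$. Lemma 2.6 now shows that $F_\infty$ is constant, which contradicts (2.15). ∎

## 3. Proof of the main theorem

### 3.1. Approximate solutions

Let $\eta_n\ge0$ be an even spatial mollifier at scale $1/n$. Let $\Phi_n$ be a mollification of $\Phi$ at the same scale, and put $h_n=e^{-n}$. We solve (1.1), (1.2) with
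$$\Sigma_n=\tau(r_n)\sigma_n,\qquad r_n(t)=\tfrac1n+\eta_n*\rho_n(t-h_n),\qquad\sigma_n(t)=\eta_n*\nabla\Phi_n\big(e_n(t-h_n)\big),$$
where
$$\tfrac1n\partial_te_n+e_n=\eta_n*\nabla u_n,\qquad e_n=0\text{ for }t\le0 .$$
On each interval $[jh_n,(j+1)h_n]$ the force $\operatorname{div}\Sigma_n$ is bounded and determined by the past. Repeated use of Theorem 2.1(i) therefore produces a global renormalized solution. With $m_n=\rho_nu_n$, it satisfies
$$\mathcal E(\rho_n,m_n)(t)+\int_0^t\!\!\int(\mathbb A\nabla u_n+\Sigma_n):\nabla u_n\le\mathcal E(\rho_0,m_0).\tag{3.1}$$

We have $\sigma_n\in\mathcal C$, so $|\sigma_n|\le1$. Moreover $\mathbb AB:B\ge\mu|B|^2$. Hence the energy and the norms in (1.6) are bounded for each $T$. The Hölder norms in time of $\nabla\Phi_n(e_n)$ and $\eta_n*\rho_n$ then grow at most polynomially in $n$. Thus the delay changes $r_n$ and $\sigma_n$ by quantities which tend to zero uniformly on $\Omega_T$.

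We pass to a subsequence, the same for all $T$, along which $u_n\rightharpoonup u$ in $L^2H_0^1$ and $\Sigma_n\rightharpoonup\Sigma$ weakly-$*$ in $L^\infty$. As in [FNP], the equations and the compact embedding $L^{2\gamma/(\gamma+1)}\subset H^{-1}$ give
$$\rho_n\to\rho\ \text{ in }C_wL^\gamma,\qquad m_n\to\rho u\ \text{ in }C_wL^{\frac{2\gamma}{\gamma+1}},\qquad m_n\otimes u_n\rightharpoonup\rho u\otimes u .$$

We may also assume that the sequence
$$\big(\rho_n,\ r_n,\ \nabla u_n-\nabla u,\ \sigma_n,\ M(1_\Omega(\Sigma_n-\Sigma))\big)$$
generates a Young measure. We denote its coordinates by $(X,Y,V,\sigma,\Theta)$, and the expectation at a point $(t,x)$ by $\langle\cdot\rangle$. Thus $\langle X\rangle=\langle Y\rangle=\rho$, $\langle V\rangle=0$ and $\langle\Theta\rangle=0$. Outside $\Omega_T$ we have $X=\rho$ and $V=0$.

For $b$ as in (2.2), the sequence $b(\rho_n)$ converges in $C_wL^\gamma(\Omega)$. We can therefore pass to the limit in (2.2):
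$$\partial_t\langle b(X)\rangle+\operatorname{div}\big(\langle b(X)\rangle u\big)=\big\langle(b(X)-Xb'(X))(\operatorname{div}u+\operatorname{tr}V)\big\rangle .\tag{3.2}$$

The approximation retains the monotonicity of the flow rule.

**Lemma 3.1.** *Almost everywhere in $\Omega_T$, for every matrix $B$,*
$$\langle\sigma:(\nabla u+V-B)\rangle\ge\Phi(\nabla u)-\Phi(B).\tag{3.3}$$

**Proof.** Let $0\le\chi\in C_c^\infty(\Omega_T)$. Removing the delay and commuting $\eta_n$ with $\chi$, we find
$$\int\chi\,\sigma_n:(\nabla u_n-B)=\int\chi\,\nabla\Phi_n(e_n):(e_n-B)-\frac1n\int\partial_t\chi\,\Phi_n(e_n)+o(1).$$
By convexity the right side is at least $\int\chi(\Phi(e_n)-\Phi(B))+o(1)$. Since $e_n\rightharpoonup\nabla u$ in $L^2$, lower semicontinuity gives (3.3) for a countable dense set of matrices $B$, and hence for all of them. ∎

### 3.2. The effective flux

The next lemma is the identity of Lions [L], with the plastic stress carried along. Put $\bar p=\langle p(X)\rangle$.

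**Lemma 3.2.** *For some $\alpha>0$, the sequence $\rho_n$ is bounded in $L^{\gamma+\alpha}_{loc}(\Omega_T)$. Almost everywhere in $\Omega_T$, for every bounded Borel function $b$,*
$$\big\langle b(X)\,(\nu\operatorname{tr}V+\Theta)\big\rangle=\big\langle b(X)\,(p(X)-\bar p)\big\rangle .\tag{3.4}$$

**Proof.** First let $b\in C^1$ be constant near infinity, with $b(0)=0$. Put
$$b_n=b(\rho_n),\qquad\Psi_n=\Delta^{-1}b_n,\qquad S_n=1_\Omega(\mathbb A\nabla u_n+\Sigma_n).$$
By (2.2),
$$Z_n:=(\partial_t+u_n\cdot\nabla)\nabla\Psi_n=[u_n^j,\partial_j\nabla\Delta^{-1}]b_n+\nabla\Delta^{-1}\big((b_n-\rho_nb'(\rho_n))\operatorname{div}u_n\big).$$
For $2<r<\infty$ and $\frac1s=\frac12+\frac1r$, the commutator maps $H^1\times L^r$ into $W^{1,s}$ [CM]. Hence
$$\|Z_n\|_{L^2W^{1,s}(\Omega)}\le C\big\||b_n|+|\rho_nb'(\rho_n)|\big\|_{L^\infty L^r}.$$
Fix $r>3$ so large that $W^{1,s}(\Omega)$ embeds compactly in $L^{2\gamma'}$.

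We test (1.2) with $\chi\nabla\Psi_n$, where $\chi\in C_c^\infty(\Omega_T)$. The bounds just given justify this by mollification. Since $\operatorname{div}\operatorname{div}(S_n-(MS_n)I)=0$, the result is
$$\int\chi\,b_n\big(MS_n-p(\rho_n)\big)=\int\chi\,m_n\cdot Z_n+\mathcal R_n .\tag{3.5}$$
Each term of $\mathcal R_n$ is the integral of a product of three factors: a derivative of $\chi$, one of $\Psi_n$, $\nabla\Psi_n$, and one of $m_n$, $m_n\otimes u_n$, $p(\rho_n)$, $S_n$, $MS_n$.

Take $b=(1+T_k)^\alpha-1$ with $\alpha=\min(1,\gamma/r)$. All terms of (3.5) other than $\int\chi b_np(\rho_n)$ are bounded uniformly in $k$ and $n$. This proves the first claim. In particular, the limit satisfies (1.2) with $\bar p$ in place of $p(\rho)$.

Now fix $b$. Then $\Psi_n$ and $\nabla\Psi_n$ converge uniformly on $\Omega_T$, and $m_n$ converges strongly in $C([0,T];W^{1,s}(\Omega)^*)$. Moreover $Z_n$ converges weakly in $L^2W^{1,s}$ to $(\partial_t+u\cdot\nabla)\nabla\Psi$, where $\Psi=\Delta^{-1}\langle b(X)\rangle$. So we can pass to the limit on the right side of (3.5).

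Testing the limit equation with $\chi\nabla\Psi$ produces the same right side. Since $MS_n=\nu\operatorname{div}u_n+M(1_\Omega\Sigma_n)$, comparison of the left sides gives (3.4). The identity is trivial for constants, and it extends from a countable family of such $b$ to all bounded Borel functions. ∎

**Corollary 3.3.** *The pair $(\rho,u)$ is renormalized. Moreover, with $D=\langle H(X)\rangle-H(\rho)\ge0$,*
$$\big\langle|p(X)-p(\rho)|^2\big\rangle\in L^1(\Omega_T),\qquad D\in L^2(\Omega_T).\tag{3.6}$$

**Proof.** Let $p_k(r)=\min(r,k)^\gamma$. Both $p_k$ and $p-p_k$ are nondecreasing, so the variance of $p_k(X)$ is at most its covariance with $p(X)$. By (3.4), Cauchy–Schwarz and Fatou's lemma,
$$\langle|p(X)-\bar p|^2\rangle\le\langle|\nu\operatorname{tr}V+\Theta|^2\rangle\in L^1(\Omega_T).$$

Next, $0\le\bar p-p(\rho)\le\gamma\langle|p(X)-\bar p|\rangle$. To see this, normalize $\bar p=1$ and use $X\ge1-|p(X)-1|$ together with $1-\rho^\gamma\le\gamma(1-\rho)$. This proves (3.6).

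Since $|T_k(X)-T_k(\rho)|^\gamma\le|p(X)-p(\rho)|$, Theorem 2.1(ii) applies with $r=2\gamma$. ∎

### 3.3. Absence of cavitation

Let $f=\langle1_{\{X=0\}}\rangle$ be the volume fraction of the cavities.

**Proposition 3.4.** *We have $f=0$ a.e. on $\{\rho>0\}$.*

**Proof.** In (3.2) take $b(r)=b_0(r/\delta)$, where $b_0$ is smooth, compactly supported and $b_0(0)=1$. As $\delta\to0$, both $b$ and $b-rb'$ converge boundedly to $1_{\{0\}}$. Thus $\dot f=\langle1_{\{X=0\}}\operatorname{tr}V\rangle$. By (3.4), for every $L\ge1$,
$$\nu\dot f=-f\bar p-\langle1_{\{X=0\}}\Theta\rangle\le Lf+\langle(|\Theta|-L)_+\rangle\quad\text{in }\Omega_T,\tag{3.7}$$
while $\dot f=0$ outside $\Omega_T$.

By (2.1) and Corollary 3.3,
$$\partial_t\big(T_k(\rho)f\big)+\operatorname{div}\big(T_k(\rho)fu\big)=\big(T_k(\rho)-\rho T_k'(\rho)\big)f\operatorname{div}u+T_k(\rho)\dot f .$$
The first term on the right is bounded by $1_{\{\rho>k\}}\rho f|\operatorname{div}u|$. It tends to zero in $L^1$, because $f\rho^{2\gamma}\le\langle|p(X)-p(\rho)|^2\rangle$ is integrable.

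In the second term we use (3.7). Lemma 2.2 and Jensen's inequality give
$$\big\|\langle(|\Theta|-L)_+\rangle\big\|_{L^\infty L^3}\le Ce^{-cL},$$
and $\rho\in L^\infty L^{3/2}$. We integrate in $x$ and let $k\to\infty$. The function $y(t)=\int\rho f\,dx$ vanishes for $t<0$ and satisfies, in distributions,
$$\nu y'\le Ly+Ce^{-cL}\qquad\text{for every }L\ge1 .$$
This is the estimate with one logarithm.

We conclude as in Yudovich's uniqueness argument [Y]. Suppose that $y$ vanishes up to time $t_0$. Then $y(t)\le Ce^{-cL+L(t-t_0)/\nu}$ for a.e. $t>t_0$. Letting $L\to\infty$, we see that $y$ vanishes up to time $t_0+c\nu$. Finitely many such steps cover $[0,T]$. ∎

### 3.4. The inequality for the stress

We can now prove the appropriate form of (1.4). In terms of the Young measure the total stress is
$$\mathbb T=\mathbb A(\nabla u+V)+\tau(Y)\sigma-p(X)I .$$
By (3.6), its variance is integrable over $\Omega_T$.

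**Proposition 3.5.** *Almost everywhere on $\{\rho>0\}$,*
$$\big\langle(\mathbb T-\langle\mathbb T\rangle):V\big\rangle\le0.\tag{3.8}$$

**Proof.** Write the momentum equation as
$$\partial_t(\rho_nu_n)+\operatorname{div}(u_n\otimes m_n)-\Delta u_n=\operatorname{div}K_n,\qquad K_n=\mathbb A\nabla u_n+\Sigma_n-p(\rho_n)I-\nabla u_n .$$
Let $\bar K$ be the weak limit of $K_n$. The sequence $K_n-\bar K$ generates the law of $K'=\mathbb T-\langle\mathbb T\rangle-V$.

As in [FMP], we truncate $K_n-\bar K$ at a level which tends to infinity slowly. This produces a sequence $K_n'$ with the same Young measure and with $\int|K_n'|^2\to\int\langle|K'|^2\rangle$. Hence $|K_n'|^2$ is equi-integrable and $K_n'\rightharpoonup0$ in $L^2$. Also $K_n-K_n'\to\bar K$ in measure. By Lemma 3.2 this convergence holds in $L^q_{loc}$ for some $q>1$.

Let $E$ be a compact subset of $\Omega_T\cap\{\rho>0\}$. Let $\chi\in C_c^\infty(\Omega_T)$, $0\le\chi\le1$, equal one near $E$. For each $n$ there is $U_n\in L^2H^1_0$ such that
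$$\partial_t(\rho_nU_n)+\operatorname{div}(U_n\otimes m_n)-\Delta U_n=\operatorname{div}(\chi K_n'),$$
$$\int_{\Omega_T}\big(|\nabla U_n|^2+\chi K_n':\nabla U_n\big)\le0 .\tag{3.9}$$

To construct it, take a linearly independent sequence in $C_c^\infty(\Omega)$ whose span is dense in that space for the $C^1$ norm. Solve the Galerkin system of order $N$ with zero initial data and with $\rho_n+1/N$ in place of $\rho_n$. The continuity equation cancels the transport term in the energy identity, so the Galerkin solutions satisfy (3.9). The equation is linear in $U_n$, and $\rho_n,m_n\in L^\infty L^{6/5}$. We can therefore pass to a weak limit in $L^2H^1_0$ as $N\to\infty$.

By (3.9) we may assume that $U_n\rightharpoonup U$ in $L^2H_0^1$. Since $K_n'\rightharpoonup0$,
$$\limsup_n\int_{\Omega_T}\big(|\nabla(U_n-U)|^2+\chi K_n':\nabla(U_n-U)\big)\le0.\tag{3.10}$$

Each component of $w_n=\chi u_n-U_n$ satisfies the equation of Proposition 2.3, with
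$$G_n=\chi(K_n-K_n'),$$
$$g_n=m_n\partial_t\chi+u_n(m_n\cdot\nabla\chi)-(K_n+2\nabla u_n)\nabla\chi-u_n\Delta\chi .$$
The required bounds hold for $q$ close to one, since $m_n$ is bounded in $L^\infty L^{2\gamma/(\gamma+1)}$ and $w_n$ in $L^2L^6$. Condition (2.3) follows from Proposition 3.4. Therefore
$$\nabla(U_n-U)-\nabla(u_n-u)\to0\quad\text{in }L^1(E),$$
and on $E$ the pair $(K_n',\nabla(U_n-U))$ generates the law of $(K',V)$.

The integrand in (3.10) is bounded below by the equi-integrable sequence $-\frac14\chi^2|K_n'|^2$. Using this bound off $E$, and lower semicontinuity on $E$, we obtain
$$\int_E\big\langle|V|^2+K':V\big\rangle\le\frac14\int_{\Omega_T\setminus E}\chi^2\langle|K'|^2\rangle .$$
The right side tends to zero as $\chi$ decreases to $1_E$. The integrand on the left is the left side of (3.8), and $E$ was arbitrary. ∎

### 3.5. Strong convergence

We first control the oscillation of the yield stress. By homogeneity,
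$$|a^{\gamma/2}-b^{\gamma/2}|^2\le C\big(H(a)-H(b)-H'(b)(a-b)\big),\qquad a,b\ge0.$$
Jensen's inequality $H(\eta_n*\rho_n)\le\eta_n*H(\rho_n)$ and Lemma 3.2 give $\langle H(Y)\rangle\le\langle H(X)\rangle$. Hence, by (1.5),
$$\langle|\tau(Y)-\tau(\rho)|^2\rangle\le CD.\tag{3.11}$$

Taking $B=\nabla u$ in (3.3) gives $\langle\sigma:V\rangle\ge0$. We insert this in (3.8), split $\tau(Y)=\tau(\rho)+(\tau(Y)-\tau(\rho))$, and use (3.11). On $\{\rho>0\}$ we obtain
$$\Gamma:=\big\langle(p(X)-\bar p)\operatorname{tr}V\big\rangle\ge\frac\mu2\langle|V|^2\rangle-CD .\tag{3.12}$$
On $\{\rho=0\}$ we have $X=0$, so $\Gamma=D=0$. Thus $\Gamma\ge-CD$ almost everywhere.

Let $H_k$ be the $C^1$ function which equals $H$ on $[0,k]$ and is affine beyond. Then $rH_k'-H_k=p_k$. Subtract the equation for $H_k(\rho)$ from (3.2) with $b=H_k$. We have
$$0\le\langle H_k(X)\rangle-H_k(\rho)\le D,\qquad|p_k(X)-p_k(\rho)|\le|p(X)-p(\rho)| .$$
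By (3.6) we may let $k\to\infty$, and we find
$$\partial_tD+\operatorname{div}(Du)+(\gamma-1)D\operatorname{div}u=-\Gamma\quad\text{in }\mathcal D'\big((-\infty,T)\times\mathbb R^3\big).$$
Here $D\in L^2$, $\Gamma\in L^1$, and $D=0$ for $t<0$.

Following [BB], we apply (2.1) with $B_\delta(D)=(D+\delta)^{1/\gamma}-\delta^{1/\gamma}$. This function satisfies $|B_\delta-\gamma DB_\delta'|\le\delta^{1/\gamma}$ and $DB_\delta'\le B_\delta$. Therefore
$$\frac d{dt}\int B_\delta(D)\le\delta^{1/\gamma}\int|\operatorname{div}u|+C\int B_\delta(D).$$
Gronwall's lemma and the limit $\delta\to0$ give $D=0$.

By strict convexity $X=\rho$, so $\rho_n\to\rho$ in $L^1(\Omega_T)$ and $\bar p=p(\rho)$. Together with Corollary 3.3, this proves item 1 of the theorem.

By (3.11), $\tau(Y)=\tau(\rho)$. Hence $\Sigma=\tau(\rho)\langle\sigma\rangle\in\tau(\rho)\mathcal C$. By (3.3) with $B=0$, the weak limit of $\Sigma_n:\nabla u_n$ is at least $\tau(\rho)\Phi(\nabla u)$. Item 2 now follows from (3.1) by lower semicontinuity.

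Finally, $X=\rho$ implies $\Gamma=0$, so (3.12) gives $V=0$ on $\{\rho>0\}$. On that set (3.3) reads
$$\Phi(B)\ge\Phi(\nabla u)+\langle\sigma\rangle:(B-\nabla u)\qquad\text{for all }B,$$
which says that $\langle\sigma\rangle\in\partial\Phi(\nabla u)$. If $\tau(0)=0$, then $\Sigma=0$ on $\{\rho=0\}$, and (1.3) holds there as well. This proves item 3 and completes the proof of Theorem 1.1. ∎
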